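# Metabelian points on genus one curves and on torsors under modular abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** B. Mazur has suggested that every curve of genus one over $\mathbb Q$ has a point in a metabelian number field. We prove this for every curve whose Jacobian has non-integral $j$-invariant, with no assumption on local points. The same conclusion holds for all torsors under semistable modular abelian varieties, in any dimension. More precisely, for each such torsor we construct an imaginary abelian field $K$ such that the torsor splits in a ring class field of $K$. The case of integral $j$-invariant remains open.

## A – INTRODUCTION

A torsor under an abelian variety over $\mathbb Q$ acquires a point over some number field, but it is hard to say which Galois groups are enough. Abelian groups are not. By Lang and Tate [15], at a place of good reduction, a local torsor of period $m$ prime to the residue characteristic splits exactly in the extensions whose ramification index is divisible by $m$. From this Clark [8] obtained genus one curves without points in $\mathbb Q^{ab}$. In §4.6 of that paper he records Mazur's suggestion that a second abelian step should always suffice.

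The known global results concern genus one curves with points everywhere locally. Çiperiani and Wiles [7] proved that such a curve has a solvable point if its Jacobian is semistable. Kim [13] recently recovered part of their theorem, with better control of the field.

Without local points there is a further difficulty. A solvable base change removes the local obstructions, but we can only afford an abelian one. What it leaves must be killed by the second abelian step. That step must also carry Heegner points, and the ramification it needs can give the wrong sign in the functional equation.

We handle this by congruences. We move the torsor to a congruent abelian variety all of whose factors have a Heegner point of infinite order. Step (10) corrects the sign and step (5) gives the non-vanishing. Kolyvagin's classes then split the torsor. No hypothesis is made on the residual representations, and all primes, including 2, are treated.

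Splitting torsors by Kolyvagin classes in an anticyclotomic tower is the method of [7]. The use of André–Oort for non-vanishing is due to Cornut [10]; see also [1], [6], [11]. In steps (4) and (6) we first make a class a $p^a$-th multiple and then bound an index independently of the level of the auxiliary primes, as Bosca [4] does for ideal classes.

Our result does not settle Mazur's question for integral $j$. We need a prime of potentially toric reduction in order to have Shimura curves over real fields of even degree, and the local conditions can force such fields on us.

## B – MAIN THEOREM AND COROLLARIES

*Definitions.* An abelian variety over $\mathbb Q$ is *modular* if it is isogenous to the variety attached to a newform of weight 2 on some $\Gamma_0(N)$. A number field is *metabelian* if it is Galois over $\mathbb Q$ and its group has abelian commutator subgroup. Ring class fields of a CM field are taken relative to its maximal real subfield.

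**Main Theorem.** *Let $A/\mathbb Q$ be either an elliptic curve with non-integral $j$-invariant or a semistable modular abelian variety. For every $c\in H^1(\mathbb Q,A)$ there is an imaginary abelian field $K$ such that $c$ splits in a ring class field of $K$.*

**Corollary 1.** *Every genus one curve over $\mathbb Q$ whose Jacobian has non-integral $j$-invariant has a point in a metabelian number field.*

This contains the theorem of [7], since a semistable curve over $\mathbb Q$ has non-integral $j$.

**Corollary 2.** *For squarefree $N$, every torsor under a simple factor of $J_0(N)$ has a point in a metabelian number field.*

**Corollary 3.** *A smooth projective curve over $\mathbb Q$ whose Jacobian is as in the Main Theorem has a divisor of degree one over a metabelian number field.*

**Corollary 4.** *For $A$ as in the Main Theorem, the least derived length of a Galois extension of $\mathbb Q$ splitting all of $H^1(\mathbb Q,A)$ is exactly 2.*

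## C – PROOFS

### I. Preliminaries

**(1) Notation, and reduction to a class of order $p^k$:**

Let $K$ be an imaginary abelian field, $F$ its maximal real subfield, and $T$ the $F$-torus $K^\times/F^\times$. The group $T(F)$ is discrete in $T(\mathbb A_f)$. The quotient is $\mathrm{Gal}(K^-/K)$, where $K^-$ is the union of the ring class fields. A complex conjugation $\tau$ acts on it by inversion. We say that a class *capitulates* if it splits in $K^-$.

Since $K^-$ grows with $K$, we may treat the primary components of $c$ separately. So let $p^kc=0$.

The variety $A$ is modular [5] and has a prime $\ell$ where its reduction is not potentially good. **We take $\ell=p$ whenever possible.** At $\ell$ the automorphic representation is $\mathrm{St}\otimes\eta$ with $\eta^2=1$, and the twist of $A$ by $\eta$ has split toric reduction. Let $\mathcal L_0/\mathbb Q_\ell$ be the field cut out by $\eta$.

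All endomorphisms of $A$ are defined over $\mathbb Q$ ([19] in the semistable case). They form an order in a totally real field $E\subset\mathbb C$ of degree $\dim A$. Let $O$ be the ring of integers of $E$, and $A_0$ an isogenous variety on which $O$ acts. We need two facts.

- **(G1)** The group $G'=\mathrm{Gal}(\overline{\mathbb Q}/K^{ab})$ acts irreducibly on each two-dimensional summand of $V_pA\otimes\overline{\mathbb Q}_p$. Indeed the newform has no complex multiplication, so the Zariski closure of the image of $G_K$ contains $\mathrm{SL}_2$ [20].
- **(G2)** Some element of $G_K$ is trivial on $K^-$ and acts on $V_pA$ by a scalar $u\ne1$. Take $g\tau g\tau$, where $g$ acts by a scalar of infinite order [3].

For a character $\chi$ of $\mathrm{Gal}(K^-/K)$, let $O_\chi$ be the ring of integers of $E(\chi)$. Let $A_\chi/K$ be $A_0\otimes_OO_\chi$ with Galois action twisted by $\chi$. Given a set $\mathcal X$ of characters, an abelian variety is *of type $\mathcal X$* if it is $K$-isogenous to a product of varieties $A_\chi$ with $\chi\in\mathcal X$.

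We use Poitou–Tate duality [16, I.4.10] in two forms, for a finite module $M$ with Cartier dual $M^*$. First, $Ш^2(M)$ is dual to $Ш^1(M^*)$. Second, for local conditions $\mathcal F\subset\mathcal G$, the image of $H^1_{\mathcal G}(M)$ in $\bigoplus_v\mathcal G_v/\mathcal F_v$ is the orthogonal of $H^1_{\mathcal F^*}(M^*)$.

**(2) The completions of $K^-$:**

Let $V$ be a finite set of finite places. *Every character of finite order of $\prod_{v\in V}T(F_v)$ extends to a character of $T(\mathbb A_f)/T(F)$.*

To see this, let $U$ be a compact open subgroup of $T(\mathbb A_f^V)$. The group $T(F)\cap U\prod_VT(F_v)$ is finitely generated. By Chevalley's theorem on congruence subgroups of $S$-units, it lies in the kernel of the given character once $U$ is small. So the character extends to an open subgroup containing $T(F)$, and then to the whole group.

Write $K_v^-$ for the local extension defined by $K^-$ above $v$. It follows that $K_v^-=F_v^{ab}$ if $v$ splits in $K$. Otherwise it is the abelian extension of $K_v$ with group $K_v^\times/F_v^\times$.

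**(3) A criterion for capitulation:**

Let $\Sigma$ be the set of places of $F$ above $\ell$, and $\pi_F$ the base change to $F$ of the automorphic representation of $A$. We impose three conditions on $K$.

- **(K1)** Each $w\in\Sigma$ is non-split in $K$, and $K_w\supset\mathcal L_0$.
- **(K2)** At every other non-split finite place, $\pi_F$ is a principal series.
- **(K3)** $F$ has two distinct places $\mathfrak p_1,\mathfrak p_2$ above $p$.

Call $\chi$ *admissible* if, for both $j=1$ and $j=2$,
$$[F:\mathbb Q]+\#\{w\in\Sigma\setminus\{\mathfrak p_j\}:\chi_w=1\}\quad\text{is odd}.$$

**Proposition.** *Let $B/K$ be of admissible type and $c\in H^1(K,B)[p^k]$. Suppose that $c$ is trivial at the places of $\Sigma$ and splits in $K_v^-$ at every other finite place. Then $c$ capitulates.*

Part II proves this, and Part III constructs $K$ and $B$.

### II. Proof of the criterion

**(4) Making the class a $p^a$-th multiple:**

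Let $\Omega$ be the largest subextension of $K^-/K$ in which $\Sigma$ splits completely. By (2), it has the same local extensions as $K^-$ outside $\Sigma$.

*For every $a\geq0$ there are a finite $L/K$ in $\Omega$ and classes $s_1,s_2\in\mathrm{Sel}_{p^\infty}(B/L)$ such that $s_j$ vanishes at all places above $\mathfrak p_j$ and $c_L$ is the image of $p^a(s_1+s_2)$.*

Put $m=p^{k+a}$ and $L^*=L(B^\vee[m],\mu_m)$, and let $m'$ divide $m$. All enlargements of $L$ take place in $\Omega$.

(a) *Every $L_0$ has a finite extension $L$ such that $\mathrm{cores}_{L/L_0}$ kills each class of $H^1(L,B^\vee[m'])$ that is trivial over $L^*$.*

Let $L_1=\Omega\cap L_0^*$ and take $[L:L_1]$ divisible by $m$. Then $\mathrm{Gal}(L^*/L)=\mathrm{Gal}(L_1^*/L_1)$. So such a class is restricted from $L_1$, and its corestriction is zero.

(b) *Let $V$ be a finite set of places of $L_0$ containing the bad places and those above $p$. Let $u_v\in H^1(L_{0,v},B[m'])$ be given for $v\in V$. Over some $L$ there is a global class with these components above $V$ whose image in $H^1(L_v,B)$ is zero at all other places.*

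Take $L$ as in (a). Let $P$ be the set of places of $L$, not above $V$, that have local degree one over $F$ and split completely in $L^*$. By Chebotarev, a class $b\in H^1(L,B^\vee[m'])$ vanishing on $P$ is trivial over $L^*$. Its pairing with the prescribed components is therefore $\sum_V\langle u_v,(\mathrm{cores}\,b)_v\rangle=0$.

By duality there is a global class with these components, unramified elsewhere except at finitely many $v\in P$. Such a place is split in $K/F$, and $\mu_m\subset F_v=L_v$. So $F_v^{ab}$ kills $H^1(L_v,B)[m]$ by Lang–Tate, and it remains to enlarge $L$.

(c) Over some $L_0$ the class $c$ is locally trivial, and we lift it to a Selmer class $s\in H^1(L_0,B[p^k])$. The obstruction to lifting $s$ along $p^a:B[m]\to B[p^k]$ lies in $Ш^2(L_0,B[p^a])$, because local Kummer classes lift. Restriction and corestriction are adjoint, so (a) shows that the obstruction dies over some $L$.

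Let $s'$ be a lift. Locally it differs from a Kummer class by a class with coefficients in $B[p^a]$. By (b) with $m'=p^a$, we may assume that $s'$ is a Selmer class. By (b) with $m'=m$, there is a Selmer class $s_1$ equal to $0$ above $\mathfrak p_1$ and to $s'$ above $\mathfrak p_2$. Put $s_2=s'-s_1$.

**(5) Finding enough Heegner characters:**

Let $\mathbb B\supset K$ be a quaternion algebra over $F$, split at exactly one real place and at all finite places outside $\Sigma$. Let $X_U/F$ be the Shimura curve of level $U$ for $\mathbb B^\times/F^\times$. It is connected, and it is projective because $F\neq\mathbb Q$. Its CM points are the $[z,\beta]$, with $z$ fixed by $K^\times$. The element $t\in T(\mathbb A_f)$ acts on them, through reciprocity, by $\beta\mapsto t\beta$.

Consider the $F$-morphisms $X_U\to A_0$ that send the Hodge class to zero. Tensoring with $\mathbb Q$ and letting $U$ shrink gives a representation $\pi$, with $(g\varphi)[z,\beta]=\varphi[z,\beta g]$. By [21, §3.2], $\pi\otimes_E\mathbb C=\bigotimes\pi_v$ is the finite part of the Jacquet–Langlands transfer of $\pi_F$.

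Call $\chi$ a *Heegner character* if $\chi^2\ne1$ and there are such a morphism $\varphi$ and a CM point $x$ for which
$$\sum_{g\in\mathrm{Gal}(H/K)}g\varphi(x)\otimes\chi(g)\in A_\chi(K)$$
has infinite order. Here $H\subset K^-$ is any finite extension over which $x$ is defined and $\chi$ is trivial.

Fix an admissible $\chi$ and $\mathfrak p\in\{\mathfrak p_1,\mathfrak p_2\}$. Let $K_\infty\subset K^-$ be the largest extension unramified outside $\mathfrak p$ whose group $\Gamma$ is a free $\mathbb Z_p$-module. For a finite group $G$, write $N_G=\sum_{g\in G}g$.

*For every $r$, and every large enough finite layer $K'$ of $K_\infty$, with group $\Gamma'$, there is $\theta\in O_\chi[\Gamma']$ such that $\theta\equiv N_{\Gamma'}\pmod{p^r}$ and $\theta(\mathrm{Res}_{K'/K}A_\chi)$ is of Heegner type.*

By admissibility we can take $\mathbb B$ with finite ramification set $\{w\in\Sigma\setminus\{\mathfrak p\}:\chi_w=1\}$. For each finite $v\neq\mathfrak p$, there is then a non-zero linear form $l_v$ on $\pi_v$ with $l_v(t\varphi)=\chi_v(t)^{-1}l_v(\varphi)$.

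This follows from the theorem of Tunnell and Saito [21, Theorem 1.3]. At split places and for principal series, the form exists on $\mathrm{GL}_2$. At $w\in\Sigma$ it exists on exactly one of the two inner forms. By (K1), the representation of the division algebra is a character trivial on $K_w^\times$, so that is the right inner form exactly when $\chi_w=1$.

Almost all $l_v$ are non-zero on the spherical vector. Choose a non-zero pure tensor $\varphi$ with $l_v(\varphi_v)=1$ for all $v\neq\mathfrak p$. Put $x_n=[z,\beta_n]$, where $\beta_n\in\mathrm{GL}_2(F_\mathfrak p)$ is chosen so that the order $K_\mathfrak p\cap\beta_nM_2(O_{F_\mathfrak p})\beta_n^{-1}$ has conductor $\mathfrak p^n$.

(a) *Suppose a finite sum $\sum a_i\varphi(t_ix_n)$, with $a_i\in\mathbb C$, vanishes in $A_0(K^-)\otimes_O\mathbb C$ for all $n$. Then $\sum a_i\chi(t_i)^{-1}=0$, where the sum is over the $t_i$ in any one coset of $T(F)T(\mathbb A_f^{\mathfrak p})$.*

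After multiplying by elements of $T(F)$, we can write the elements of the $j$-th coset as $t_i=u_jt_i'$, with $u_j\in T(F_\mathfrak p)$ and $t_i'\in T(\mathbb A_f^\mathfrak p)$. The relation becomes
$$\sum_{j=1}^s\varphi_j(u_jx_n)=0,\qquad \varphi_j=\sum a_it'_i\varphi .$$
Choose a small level $U$ fixing all the $\varphi_j$. The points $(u_jx_n)_j\in X_U^s$ lie in one Hecke orbit. By André–Oort, which is unconditional in this case [14], infinitely many of them are Zariski dense in a special subvariety $Z$.

Every projection of $Z$ is non-constant, since the conductors grow. By the description of special subvarieties of a power of a Shimura curve (compare [6]), either $Z$ is a geometric component of $X_U^s$, or two coordinates $j\ne j'$ are related on $Z$ by a fixed Hecke correspondence.

In the second case put $u=u_j/u_{j'}$. For infinitely many $n$ there is $\varepsilon_n\in T(F)$ such that $\beta_n^{-1}\varepsilon_nu\beta_n$ lies in a fixed compact set modulo the centre. Away from $\mathfrak p$ this bounds $\varepsilon_n$. At $\mathfrak p$ it gives $\varepsilon_nu$ a representative, with norm of bounded valuation, in the order of conductor $\mathfrak p^n$. Hence $\varepsilon_nu\to1$ in $T(F_\mathfrak p)$. By discreteness the $\varepsilon_n$ take finitely many values, so $u$ is the $\mathfrak p$-component of an element of $T(F)$. This is impossible, since the two cosets are distinct.

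So $Z$ is a component. All our points are defined over a subextension of $K^-$ in which almost all primes inert in $K/F$ split completely. Reduction at two of them shows that $A_0$ has finite torsion there.

Now expand the $\varphi_j$ along complex numbers linearly independent over $E$, and clear denominators and torsion. We obtain morphisms $\sum_j\varphi'_j(x_j)$ that vanish on $Z$. Each $\varphi'_j$ is then constant on one geometric component of $X_U$, hence on all of them, so it is zero in $\pi$. Thus $\varphi_j=0$, and applying $\bigotimes_{v\ne\mathfrak p}l_v$ proves (a).

(b) Let $\Psi$ be the set of characters $\rho$ of $\Gamma$ of finite order for which $\chi\rho$ is a Heegner character. It is stable under conjugation over $E(\chi)$. Let $\mathcal C$ be the module of locally constant functions $\Gamma\to O_\chi$, and let $\mathcal M\subset\mathcal C$ consist of those that are linear combinations of elements of $\Psi$.

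Identify functions on $\Gamma'$ with $O_\chi[\Gamma']$, so that the constant $1$ corresponds to $N_{\Gamma'}$. It is enough to show that $1\in\mathcal M+p^r\mathcal C$.

Suppose not. Since $\mathcal C/\mathcal M$ is torsion-free, there is a measure on $\Gamma$, with values in a completion of $O_\chi$ above $p$, that vanishes on $\Psi$ but not on $1$. Its norm to $\mathbb Z_p[[\Gamma]]$ has the same properties.

By Monsky's theorem [17], the characters of finite order at which such a measure vanishes form a finite union of sets, each defined by equations $\rho(\gamma)=\zeta$. Here none of these sets contains $1$. So there are finitely many $\gamma_j\in\Gamma$ and roots of unity $\zeta_j\ne1$ with
$$\prod_j(\rho(\gamma_j)-\zeta_j)=0\qquad\text{for all }\rho\in\Psi.$$

Let $U'\subset T(\mathbb A_f^\mathfrak p)$ be a compact open subgroup that fixes $\varphi$ and lies in $\ker\chi$. The group $T(\mathbb A_f)/T(F)U'$ maps onto $\Gamma$ with finite kernel $G_0$. Lift the $\gamma_j$ to elements $g_j$ of this group, and put
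$$\alpha=\Big(\sum_{g\in G_0}\chi(g)g\Big)\prod_j\big(\chi(g_j)^{-1}g_j^{-1}-\zeta_j\big)=\sum a_it_i,$$
with representatives $t_i\in T(\mathbb A_f)$. Then
$$\sum a_i\chi(t_i)^{-1}=|G_0|\prod_j(1-\zeta_j)\ne0.$$

By the definition of $\Psi$, the element $\alpha$ kills every eigencomponent of $\varphi(x_n)$, except perhaps those for characters of order at most 2. Choose a square $\gamma\in T(F_\mathfrak p)$ such that no $\gamma t_i$ lies in the coset of any $t_{i'}$. This excludes only countably many elements. Then $(\gamma-1)\alpha$ kills every $\varphi(x_n)$, and (a) gives $\sum a_i\chi(t_i)^{-1}=0$, a contradiction.

**(6) A uniform bound for what the Kolyvagin classes miss:**

*There is an integer $a$, depending only on $A$, $K$ and $p$, such that $p^aШ(C/K)[p^\infty]$ capitulates for every $C$ of Heegner type.*

Let $C$ be isogenous to a product of varieties $W=A_\chi$, with each $\chi$ a Heegner character. Nekovář's theorem [18, Theorem 3.2] says that, in the absence of complex multiplication, a non-torsion $\chi$-component of a CM point forces the corresponding part of $Ш$ to be finite. So each $Ш(W/K)[p^\infty]$ is finite.

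Let $H$ be the compositum of the fields attached to these $\chi$ in the Appendix, and put $K_n=H(A_0[p^n])$. We take $n$ large, and "bounded" means bounded independently of $n$.

A *Kolyvagin prime* is a prime $\lambda$ of $F$, outside a fixed finite set, whose Frobenius in $K_n$ is conjugate to $\tau$. It is inert in $K$. For each $W$ and each squarefree product $\mathfrak m$ of such primes, the Appendix constructs $\kappa(\mathfrak m)\in H^1(K,W[p^n])$, with image $d(\mathfrak m)\in H^1(K,W)$. These classes have three properties.

- **(E1)** $\kappa(1)$ is the Kummer class of a point of infinite order that does not depend on $n$.
- **(E2)** $d(\mathfrak m)$ capitulates and is locally trivial outside $\mathfrak m$.
- **(E3)** For each $\lambda$ there is an $O_\chi$-linear isomorphism $H^1_{ur}(K_\lambda,W[p^n])\to H^1(K_\lambda,W)[p^n]$ that sends $\kappa(\mathfrak m)_\lambda$ to $d(\mathfrak m\lambda)_\lambda$ whenever $\lambda\nmid\mathfrak m$.

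Let $b$ be a class with coefficients in a module on which $G_{K_n}$ acts trivially. For $h\in G_{K_n}$ put
$$b[h]=b((\tau h)^2)=b(h)+b(\tau h\tau).$$
This is a homomorphism in $h$. Given $h$ and finitely many classes $b$, Chebotarev gives infinitely many Kolyvagin primes with $b(\mathrm{Frob}_\lambda)=b[h]$. By (G2) and Sah's lemma, $u-1$ kills the kernel of restriction to $K_n$ for all the modules used below.

(a) *Choice of the primes.* A *component* is a module $M=W[p^n]\otimes_{O_\chi}\mathcal O$, where $\mathcal O$ is a completion of $O_\chi$ above $p$. It is free of rank 2 over $\mathcal O/p^n$. We make two remarks.

First, let $b_1,\dots,b_s\in H^1(K,M)$, with $s\le2$, be *almost independent*: their module of relations over $\mathcal O/p^n$ has bounded exponent. Then the vectors $(b_j[h])_j$ span a submodule of bounded index in $M^s$.

Indeed, let $J\subset M^s\oplus M^s$ be the span of the pairs $((b_j(h))_j,(b_j(\tau h\tau))_j)$. It is stable under $G_K$, which acts on the two halves through the twists by $\chi$ and $\chi^{-1}$. In characteristic zero these twists are absolutely irreducible and non-isomorphic, by (G1) and $\chi^2\neq1$. So the image of $\mathcal O[G_K]$ has finite index in $M_2(\mathcal O)^2$. Hence $J$ contains a bounded multiple of $(M\otimes J')\oplus0$, where $J'\subset(\mathcal O/p^n)^s$ is spanned by the vectors $(l(b_j(h)))_j$ for linear forms $l$ on $M$. The orthogonal of $J'$ is the module of relations over $K_n$, which has bounded exponent. The remark follows.

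Second, let $q_1,\dots,q_m$, with $m$ bounded, be linear or quadratic forms in such homomorphisms. Suppose that each $q_j$ has bounded valuation at some $h_j$. Then, writing the group additively, every $h$ is a difference of two elements at which all the $q_j$ have bounded valuation, with a bound independent of $h$.

Indeed, put $h'=\sum n_jh_j$ and lift $\prod_jq_j(h')q_j(h+h')$ to a polynomial in the $n_j$ over a $p$-adic ring of integers. Its degree is at most $4m$. By Gauss's lemma it has a coefficient of bounded valuation. By interpolation it has bounded valuation at some point of $\{0,\dots,4m\}^m$.

By (E1) and these remarks, there is a Kolyvagin prime $\lambda_0$ at which $\kappa(1)$ has bounded valuation in every component. By (E3) the same holds for $d(\lambda_0)_{\lambda_0}$, whereas $d(1)=0$. So $\kappa(1)$ and $\kappa(\lambda_0)$ are almost independent.

The first remark now shows that $q(h)=\det(\kappa(1)[h],\kappa(\lambda_0)[h])$ takes a value of bounded valuation in each component. Here we use that the values of a quadratic form on a group and on its linear span generate the same ideal. The second remark gives a bound such that the elements $h$ satisfying it in every component generate $G_{K_n}$. Call a Kolyvagin prime $\lambda\neq\lambda_0$ *good* if these determinants, evaluated at its Frobenius, satisfy this bound.

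(b) *There is a bounded $e$ such that $p^ed$ capitulates whenever $d\in H^1(K,C)[p^n]$ is locally trivial outside the good primes.*

By isogeny we may take $C=W$. At a good prime $\lambda$, the classes $d(\lambda)$ and $d(\lambda\lambda_0)$ span a submodule of bounded index in $H^1(K_\lambda,W)[p^n]$, by (E3). So, modulo classes that capitulate, a bounded multiple of $d$ is locally trivial outside $\lambda_0$. By reciprocity, its component at $\lambda_0$ is orthogonal to $W^\vee(K)$.

Put $R=O_\chi/p^n$. The group $H^1(K_{\lambda_0},W)[p^n]$ has order $|R|^2$. Since $W^\vee$ is isogenous to $W$, the choice of $\lambda_0$ shows that the image of $W^\vee(K)$ in the dual group has order at least $|R|$, up to a bounded factor. Its orthogonal therefore contains $R\,d(\lambda_0)_{\lambda_0}$ with bounded index. After another bounded multiplication and the subtraction of a multiple of $d(\lambda_0)$, we are in the finite group $Ш(W/K)[p^\infty]$. This proves (b).

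(c) Fix this $e$, and take $n$ so large that $G_{K_n}$ acts trivially on $C^\vee[p^e]$. Let $\mathcal N$ be the group of Selmer classes in $H^1(K,C^\vee[p^e])$ that vanish at all good primes. *Then $\mathcal N$ is killed by $p^{a_0}$, where $a_0$ depends only on $A$, $K$ and $p$.*

For $b\in\mathcal N$, (a) gives $b(\tau h\tau)=-b(h)$ for all $h\in G_{K_n}$. Replacing $h$ by $ghg^{-1}$ shows that $g-\tau g\tau$ kills the $G_K$-module $b(G_{K_n})$, for every $g\in G'$.

The ring $\mathbb Z_p[G']$ acts on $T_pC^\vee$ through its image $\mathcal A$ in $\mathrm{End}(V_pA)$, which does not depend on $C$. By (G1), $\mathcal A\otimes\overline{\mathbb Q}_p$ is a product of algebras $M_2$. Conjugation by $\tau$, which has eigenvalues $1$ and $-1$, is non-trivial on each of them. So the elements $g-\tau g\tau$ generate a two-sided ideal of finite index in $\mathcal A$. This index, multiplied by $u-1$, kills $b$.

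(d) Let $c\in Ш(C/K)[p^k]$ and take $n\ge k+e$. The obstruction to dividing $c$ by $p^e$ lies in $Ш^2(K,C[p^e])$, which is dual to a subgroup of $\mathcal N$. So $p^{a_0}c=p^ec'$ for some $c'$, and the local components of $c'$ are killed by $p^e$.

The Selmer group is finite, so a finite set $Q$ of good primes suffices to define $\mathcal N$. By duality, $p^{a_0}$ kills the cokernel of
$$H^1(K,C[p^e])\longrightarrow\bigoplus_{v\notin Q}H^1(K_v,C)[p^e].$$
We can thus change $p^{a_0}c'$ by a class killed by $p^e$ to get a class $d$ that is locally trivial outside $Q$. It is killed by $p^n$, and $p^{2a_0}c=p^ed$ capitulates by (b). So $a=2a_0$ works.

**(7) Does the class capitulate?**

Take $a$ as in (6) and apply (4). The variety $B_0=\mathrm{Res}_{L/K}B$ is again of admissible type, because $\Sigma$ splits completely in $L$. By Shapiro's lemma, it suffices to treat a class $s\in\mathrm{Sel}_{p^\infty}(B_0/K)$ that vanishes above some $\mathfrak p\in\{\mathfrak p_1,\mathfrak p_2\}$, and to show that the image of $p^as$ in $H^1(K,B_0)$ capitulates.

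Choose an isogeny $\prod W_i\to B_0$, with $W_i=A_{\chi_i}$ and each $\chi_i$ admissible. Let $M_r$ be the image of $\prod W_i[p^r]$. These groups exhaust $B_0[p^\infty]$, so $s$ comes from $H^1(K,M_r)$ for some $r$. Let $V$ be a finite set containing the places above $p$, the bad places, and the places where this class ramifies. After increasing $r$, its component in $H^1(K_v,M_r)$ at $v\in V$ is as follows.

- It is zero if $v\mid\mathfrak p$. It is also zero if $v\nmid p$, since then $B_0(K_v)\otimes\mathbb Q_p/\mathbb Z_p=0$.
- Otherwise it is the image of the Kummer classes of points $P_i\in W_i(K_v)$ that reduce into the identity components of the Néron models. Such points form subgroups of finite index, so they account for all of $B_0(K_v)\otimes\mathbb Q_p/\mathbb Z_p$.

For this $r$, step (5) gives a layer $K'$ and elements $\theta_i$. Let $C\subset\mathrm{Res}_{K'/K}B_0$ be the sum of the images of the $\theta_i(\mathrm{Res}_{K'/K}W_i)$. It is of Heegner type. On $p^r$-torsion, $\theta_i$ agrees with the norm, which maps onto $W_i[p^r]$. So $M_r\subset C$, and $s$ defines a class in $H^1(K,C)$.

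This class is locally trivial. Outside $V$ it is unramified and $C$ has good reduction. At places of the first kind it is zero. At places of the second kind $K'/K$ is unramified, so by Lang's theorem $P_i$ is the norm of a point $P_i'\in(\mathrm{Res}_{K'/K}W_i)(K_v)$. The local class is then the Kummer class of $\sum\theta_iP_i'\in C(K_v)$.

By (6), $p^as$ capitulates in $C$, and hence in $\mathrm{Res}_{K'/K}B_0$. Over $K'$, the variety $B_0$ is a direct factor of the latter. The Proposition is proved. ∎

### III. Proof of the main theorem: construction of $K$ and $B$

**(8) The local splitting fields:**

We return to $c\in H^1(\mathbb Q,A)$ and lift it to $\tilde c\in H^1(\mathbb Q,A[p^k])$. Let $S$ be the set of primes $v\ne\ell$ that equal $p$, are bad for $A$, or are ramified for $\tilde c$. At the primes outside $S\cup\{\ell\}$, the class $c$ is trivial.

We shall use the following remark twice.

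$(*)$ Let $G_{F_w}$ act on a finite abelian $p$-group $M$ through the character of a quadratic extension $K_w/F_w$ of local fields. Then every class in $H^1(F_w,M)$ splits in a $p$-extension of $K_w$ whose group is a quotient of $K_w^\times/F_w^\times$.

Indeed, a cocycle gives a homomorphism to $M\rtimes\{\pm1\}$ that sends each $g\notin G_{K_w}$ to an involution. Its restriction to $G_{K_w}$ therefore kills the transfers $g^2$ of these elements, and these elements generate $G_{F_w}$.

*At $\ell$.* Let $Y$ be the period lattice in the rigid uniformization of $A$. The Galois group acts on it through $\eta$. Over any extension of $\mathcal L_0$, Hilbert's Theorem 90 embeds $H^1(A)$ in $H^2(Y)=H^1(Y\otimes\mathbb Q/\mathbb Z)$. So $c$ splits in a finite abelian $p$-extension $\mathcal L_1/\mathcal L_0$. If $\eta\ne1$, then by $(*)$ its group can be taken to be a quotient of $\mathcal L_0^\times/\mathbb Q_\ell^\times$.

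*At $v\in S$.* There are characters $\psi_v,\xi_v$ of $G_{\mathbb Q_v}$, of finite order and with $\xi_v^2=1$, that have the following property. If $w\mid v$, if $\psi_v$ is trivial over $F_w$, and if $K/F$ is given at $w$ by $\xi_v$, then $c$ splits in $K_w^-$ and (K2) holds at $w$.

(i) Let $v\ne p$. Choose a finite Galois extension splitting $c$, and let $p^r$ be the $p$-part of its ramification index. Take $\xi_v=1$ and let $\psi_v$ cut out $\mathbb Q_v(\mu_{p^r})$. The splitting field then has degree prime to $p$ over $F_w^{ab}$, so $c$ splits in $F_w^{ab}$.

(ii) Let $v=p$, where the reduction is potentially good by the choice of $\ell$. Let $\mathcal D$ be the quotient of $A[p^\infty]$ defined by the largest quotient of $V_pA$ on which inertia acts through a finite group. Coates and Greenberg [9, Proposition 4.3] prove that, over a deeply ramified field, the Kummer image is the kernel of $H^1(A[p^\infty])\to H^1(\mathcal D)$. This applies to $K_w^-$, which contains a ramified $\mathbb Z_p$-extension of $K_w$. So we need only split the image of $\tilde c$ in $H^1(\mathcal D[p^k])$.

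If the reduction is good, $\mathcal D$ is unramified. Otherwise $A$ is an elliptic curve and $\mathcal D$ has corank at most one. When the action on $\mathcal D[p^k]$ is through a cyclic group, let $\psi_p$ cut out that group and take $\xi_p=1$. The class becomes a homomorphism over $F_w$, and so splits in $F_w^{ab}$.

The only remaining case is that of an elliptic curve with $p=2$ and potentially good ordinary reduction. Its local representation is a principal series. Write the character of $\mathcal D$ as the product of $\xi_2$, with values $\pm1$, and a character with values in $1+4\mathbb Z_2$. Let $\psi_2$ cut out the reduction of the latter modulo $2^k$. We conclude as before if $\xi_2$ is trivial over $F_w$, and by $(*)$ otherwise.

We shall define $K$ by a group of Dirichlet characters. This group will be generated by one odd character $\xi$ with components $\xi_v$ on $S$, together with even characters whose components generate groups containing the $\psi_v$. The character of $K/F$ is then the restriction of $\xi$. So (K2) holds, and $c$ splits in $K_w^-$ for all finite $w\notin\Sigma$.

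The characters come from the Grunwald–Wang theorem [2, Ch. X]. Finitely many local characters of order dividing $n$ are the components of a Dirichlet character of order dividing $n$, subject to one condition: if $8\mid n$ and the component $\omega_2$ at 2 is prescribed, then $\omega_2(2)^{n/2}=1$. In particular there is no obstruction when the order is left free.

When $\eta\neq1$ and $\ell\ne p$, let $q$ be the order of the $p$-part of $\mathcal L_0^\times/\mathbb Q_\ell^\times$.

**(9) Existence of $K$ when $\eta=1$, or when $\ell\neq p$ and $q\le2$:**

Here $\mathcal L_1/\mathbb Q_\ell$ is abelian. Let $\mathfrak Y$ be its character group. We take $B=A$. It is enough to arrange (K1), (K3), $K_w\supset\mathcal L_1$, and the admissibility of the trivial character.

*Suppose $\ell\ne p$.* Let $2^m$ exceed the orders of all the local characters met so far. We choose two characters $\xi_\ell,\psi_\ell$ of $\mathbb Q_\ell^\times$.

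- If $\ell$ is odd, let $\xi_\ell$ be trivial on $\ell$, with order the 2-part of $\ell-1$. Let $\psi_\ell$ be unramified of order $2^m$.
- If $\ell=2$, then $p$ is odd and $\eta$ generates the 2-part of $\mathfrak Y$. Let $\psi_\ell$ have order $2^m$ with $\psi_\ell(2)=1$. Choose a quadratic $\xi_\ell\notin\langle\psi_\ell\rangle$ with $\eta\in\langle\xi_\ell,\psi_\ell\rangle$.

In both cases the product $\langle\xi_\ell\rangle\times\langle\psi_\ell\rangle$ is direct and contains the 2-part of $\mathfrak Y$.

Grunwald–Wang gives an odd $\xi$ and an even $\psi$, with these components at $\ell$ and of the same orders, whose components on $S$ are the $\xi_v$ and the 2-parts of the $\psi_v$. The condition at 2 holds by our choices. Add characters of odd order that realize the odd parts of $\mathfrak Y$ and of the $\psi_v$. Add also a cubic character trivial at $p$, which gives (K3).

Localization at $\ell$ is injective on the 2-part of the resulting group. So $K$ has an odd number of places above $\ell$. They are therefore non-split in $K/F$, and $|\Sigma|$ is odd. Since $[F:\mathbb Q]$ is even, the trivial character is admissible.

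*Suppose $\ell=p$.* Choose a quadratic character $\xi_\ell$ and a finite group $\mathfrak Y'$ not containing it, with $\mathfrak Y\subset\langle\xi_\ell\rangle\mathfrak Y'$. For odd $p$ take $\mathfrak Y'=\mathfrak Y$. For $p=2$ take $\xi_\ell(-1)=-1$, and let $\mathfrak Y'$ consist of the elements of $\langle\xi_\ell\rangle\mathfrak Y$ that are trivial on $-1$.

Take $\xi$ quadratic with component $\xi_\ell$. Take even characters whose components at $\ell$ generate exactly $\mathfrak Y'$, and include a quadratic one that is trivial at $\ell$. Then (K1) holds and $K_w\supset\mathcal L_1$. Both $|\Sigma|$ and $[F:\mathbb Q]$ are even. So (K3) holds, and the trivial character is admissible because $\mathfrak p_j\in\Sigma$.

**(10) Existence of $K$ and $B$ in the remaining case:**

Now $\eta\ne1$, and either $\ell=p$ or $q\ge3$. Put $q_0=[\mathcal L_1:\mathcal L_0]$. Choose a finite $p$-quotient $\Delta$ of $\mathcal L_0^\times/\mathbb Q_\ell^\times$ whose field contains $\mathcal L_1$. If $\ell\neq p$, take the whole $p$-part, of order $q$. If $\ell=p$, take one of order $q\ge p^kq_0$.

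Take $\xi$ quadratic with $\xi_\ell=\eta$, and take all the even characters trivial at $\ell$. Include one of large order that is also trivial at $p$. Then (K1)–(K3) hold, $K_w=\mathcal L_0$ for $w\in\Sigma$, and $|\Sigma|=[F:\mathbb Q]$ is as large as we wish.

Put $J(\chi)=\{w\in\Sigma:\chi_w\ne1\}$. Admissibility now means:

- $|J(\chi)|$ is odd, if $\ell\ne p$;
- $|J(\chi)\setminus\{\mathfrak p_j\}|$ is even for $j=1,2$, if $\ell=p$.

By (2), there is a finite $L/K$ in $K^-$, with group $G$, whose decomposition groups $\Delta_w$ at $w\in\Sigma$ are copies of $\Delta$ and form a direct product. Let $\Lambda\subset\mathbb Z[G]$ be the ideal of elements killed by every non-admissible character. Then
$$B=A\otimes\Lambda\subset A\otimes\mathbb Z[G]=\mathrm{Res}_{L/K}A$$
is of admissible type. Let $\Delta_w^0\subset\Delta_w$ be the subgroup fixing $\mathcal L_1$.

*For each $w\in\Sigma$ there is a $\Delta_w^0$-invariant $\theta_w\in\Lambda$ such that*
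$$\sum_{g\in\Delta_w/\Delta_w^0}g\theta_w\equiv N_G\pmod{p^k}.\tag{$**$}$$

We may work in the group ring of $\prod\Delta_w$, and multiply afterwards by a sum of coset representatives. Write $N_w=N_{\Delta_w}$ and $N'=\prod_{w'\ne w}N_{w'}$.

Suppose that $\nu_0,\nu_1\in\mathbb Z[\prod_{w'\ne w}\Delta_{w'}]$ are both congruent to $N'$ modulo $p^kq_0$. Suppose that each character not killing $\nu_0$ becomes admissible when completed by $\chi_w=1$. Suppose the same of $\nu_1$, with $\chi_w\ne1$. Then
$$\theta_w=N_{\Delta_w^0}\,\nu_1+N_w\,\frac{\nu_0-\nu_1}{q_0}$$
lies in $\Lambda$, and its trace is $N_w\nu_0$, as required. It remains to find $\nu_0$ and $\nu_1$.

If $\ell=p$, choose a three-element set $J\subset\Sigma$ containing $w$, $\mathfrak p_1$ and $\mathfrak p_2$. Take
$$\nu_0=N',\qquad\nu_1=\prod_{w'\in J\setminus\{w\}}(N_{w'}-q)\prod_{w'\notin J}N_{w'}.$$

If $\ell\ne p$, take $\nu_1=N'$. For $\nu_0$, choose a set $I\subset\Sigma\setminus\{w\}$ of $2r$ places and put
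$$Z=\prod_{j=1}^r\Big(\sum_{w'\in I}(q-N_{w'})-2jq\Big).$$
At a character with $i$ non-trivial components in $I$, this element takes the value $q^r\prod_j(i-2j)$. That value is zero for $i=2,4,\dots,2r$. Hence
$$\prod_{w'\in I}N_{w'}-\delta Z,\qquad\text{where }\delta=\frac{q^r}{(-2)^r\,r!},$$
vanishes for every even $i$, including $i=0$.

For odd $p$ we have $v_p(\delta)\ge r/2$. For $p=2$ we have $q\ge4$, so $v_2(\delta)$ is at least the sum of the binary digits of $r$. We can therefore choose $r$, before choosing $K$, so that $\delta\in p^kq_0\mathbb Z_{(p)}$. To obtain $\nu_0$, multiply the displayed element by the $N_{w'}$ for $w'\notin I\cup\{w\}$, and by an integer congruent to 1 modulo $p^kq_0$ that clears the denominator. This proves $(**)$.

By $(**)$, the diagonal copy $A[p^k]\otimes N_G$ of $A[p^k]$ lies in $B$. So $\tilde c$ defines a class $c_B\in H^1(K,B)$.

At $w\in\Sigma$, the element $\theta_w$ defines a $K_w$-homomorphism
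$$\mathrm{Res}_{\mathcal L_1/\mathcal L_0}A=A\otimes\mathbb Z[\Delta_w/\Delta_w^0]\longrightarrow B$$
that extends the inclusion of $A[p^k]$. Since $\mathcal L_1$ splits $c$, the class $c_B$ is trivial at $w$.

Over $L$, the left side of $(**)$ defines a homomorphism $A\to B$ that extends the same inclusion. So at every other finite place, $c_B$ splits in $K_v^-$ because $c$ does.

By the Proposition, $c_B$ capitulates. Hence so does the image of $c$ in $H^1(K,\mathrm{Res}_{L/K}A)$. Over $L$, the variety $A$ is a direct factor of this restriction of scalars, so $c$ capitulates. The Main Theorem is proved. ∎

### IV. Proofs of corollaries

A ring class field of an abelian field $K$ lies in $K^{ab}$, so its Galois closure over $\mathbb Q$ is metabelian. A genus one curve is a torsor under its Jacobian, which gives Corollary 1. For squarefree $N$, the simple factors of $J_0(N)$ are modular and semistable, which gives Corollary 2.

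For Corollary 3, the torsor $\mathrm{Pic}^1$ has a point over a metabelian field. The obstruction to representing that point by a rational divisor is a Brauer class. Adjoining suitable roots of unity kills this class and keeps the field metabelian.

For Corollary 4, only the lower bound remains, and we argue as in [8]. Fix an odd prime $p$. There are infinitely many good primes $v$ whose Frobenius acts as $\tau$ on $A[p]$ and $\mu_p$. For these, $H^1(\mathbb Q_v,A)[p]\ne0$ and $p\nmid v(v-1)$. By duality, the map $H^1(\mathbb Q,A[p])\to\bigoplus_vH^1(\mathbb Q_v,A)[p]$ has finite cokernel. So some torsor of period $p$ is non-trivial at such a $v$. By Lang–Tate, it has no point in $\mathbb Q_v^{ab}$.

## D – APPENDIX

**Definition of $\kappa(\mathfrak m)$.** These are Kolyvagin's classes, written with McCallum's cocycle; see [12] and [18]. We give the construction in order to check that it needs no condition on $p$.

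Let $\varphi$ and $x=[z,\beta]$ be attached to the Heegner character $\chi$. Shrink $U$ so that $T(\mathbb A_f)\cap\beta U\beta^{-1}$ lies in $\ker\chi$ and meets $T(F)$ trivially. Let $H_1$ be the field of definition of $x$ over $K$. Exclude the finitely many primes that divide $p$ or at which the data are ramified or not maximal.

For a Kolyvagin prime $\lambda$, both $N\lambda+1$ and the Hecke eigenvalue $a_\lambda$ lie in $p^nO$. Changing $\beta$ at each $\lambda\mid\mathfrak m$, so that the local order has conductor $\lambda$, gives a point $x_\mathfrak m$ with field $H_\mathfrak m\subset K^-$. The extension $H_\mathfrak m/H_1$ is unramified outside $\mathfrak m$. Its group is the product of the inertia groups $\langle\sigma_\lambda\rangle$, each cyclic of order $N\lambda+1$. A Kolyvagin prime not dividing $\mathfrak m$ splits completely in $H_\mathfrak m/K$.

Put $y_\mathfrak m=\varphi(x_\mathfrak m)$. After replacing $\varphi$ by a fixed multiple, the norm and congruence relations [18, §4] read
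$$\mathrm{Tr}_{H_{\mathfrak m\lambda}/H_\mathfrak m}\,y_{\mathfrak m\lambda}=a_\lambda y_\mathfrak m,\qquad y_{\mathfrak m\lambda}\equiv\mathrm{Fr}\,y_\mathfrak m .$$
The congruence holds at every prime above $\lambda$, and $\mathrm{Fr}$ is the Frobenius of the reduction of $A_0/F$ at $\lambda$.

By (G1), the group $A_0(K^-)[p^\infty]$ is finite. So after a further fixed multiplication, all the $y_\mathfrak m$ lie in a Galois-stable $O$-submodule $\mathcal P\subset A_0(K^-)$ without $p$-torsion.

Put $D_\lambda=\sum_{i=1}^{N\lambda}i\sigma_\lambda^i$ and $P_\mathfrak m=\prod_{\lambda\mid\mathfrak m}D_\lambda\,y_\mathfrak m$. The identity $(\sigma_\lambda-1)D_\lambda=N\lambda+1-\mathrm{Tr}$ shows that $(g-1)P_\mathfrak m\in p^n\mathcal P$ for all $g\in G_{H_1}$. Choose $P'$ with $p^nP'=P_\mathfrak m$, and let $\kappa'(\mathfrak m)\in H^1(H_1,A_0[p^n])$ be the class of
$$g\longmapsto(g-1)P'-\frac{(g-1)P_\mathfrak m}{p^n},$$
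where the division takes place in $\mathcal P$. Finally, set
$$\kappa(\mathfrak m)=\mathrm{cores}_{H_1/K}(\kappa'(\mathfrak m)\otimes1).$$

Property (E1) is the definition of a Heegner character.

For (E2), the image of $\kappa'(\mathfrak m)$ in $H^1(H_1,A_0)$ is inflated from $H_\mathfrak m/H_1$. So it capitulates, as does its corestriction. Outside $\mathfrak m$ it is unramified, and is therefore killed locally by the order of the component group [16, I.3.8]. One last fixed multiplication of $\varphi$ makes it locally trivial there.

For (E3), reduce at a prime above $\lambda\nmid\mathfrak m$. Reduction is injective on $A_0[p^n]$. The two relations, together with $\mathrm{Fr}^2-a_\lambda\mathrm{Fr}+N\lambda=0$, give
$$\kappa'(\mathfrak m)(\mathrm{Frob})=\frac{a_\lambda\mathrm{Fr}-(N\lambda+1)}{p^n}\,\widetilde P_\mathfrak m,\qquad
\kappa'(\mathfrak m\lambda)(\sigma_\lambda)=\frac{a_\lambda-(N\lambda+1)\mathrm{Fr}}{p^n}\,\widetilde P_\mathfrak m .$$
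Since $\mathrm{Fr}^2$ fixes $\widetilde P_\mathfrak m$, the second value is $\mathrm{Fr}$ applied to the first. The same holds for all conjugates of these classes, and hence for their corestrictions. Evaluation at Frobenius and at $\sigma_\lambda$ identifies the two groups in (E3) with $W[p^n]$. The required isomorphism is then $\mathrm{Fr}\otimes1$.
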